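\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\mass}{{\mathbf M}}
\newcommand{\vol}{{\rm vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Ma\~n\'e's conjectures in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We disprove Ma\~n\'e's conjectures for mass-minimizing currents of higher codimension. If $k\ge4$, every closed manifold of dimension at least $2k+3$ carries an open set of metrics for which no non-zero integral $k$-cycle minimizes mass in its real homology class. Open sets of counterexamples exist already in codimension two.
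\end{abstract}
\maketitle

\section{Introduction}

This paper is about cycles of least volume in a real homology class. Let $N$ be a closed connected manifold of dimension $d$, with a Riemannian metric $g$. By a $k$-cycle we mean a real $k$-dimensional current $T$ with no boundary and with finite mass $\mass_g(T)$. The stable norm of $h\in H_k(N;\R)$ is
\begin{equation}\label{stable}
\|h\|_g=\min\{\mass_g(T)\ \colon\ [T]=h\},
\end{equation}
and the dual norm on $H^k(N;\R)$ is denoted in the same way. For $k=1$ this is the Aubry-Mather theory of the geodesic flow. For $k=d-1$ it is the parametric form of the theory of Moser and Bangert (\cite{Moser86}, \cite{Bangert}, \cite{AB}). The two norms play the part of Mather's functions $\beta$ and $\alpha$, and conformal factors play the part of potentials.

\begin{definition}
A cycle which attains the minimum in (\ref{stable}) is a $(g,h)$-minimizer. If $c\in H^k(N;\R)$ is not zero, a $(g,c)$-minimizer is a non-zero cycle $T$ such that $\langle c,[T]\rangle=\|c\|_g\,\mass_g(T)$. A cycle is periodic if it is a real multiple of an integral cycle. A class has a rational direction if it is a real multiple of an integral class.
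\end{definition}

For an integral class $h$, let $m_g(h)$ be the least mass of an integral cycle in $h$. The two minimum problems are related as follows.

\begin{theorem}[\cite{Federer}]\label{federer}
For every integral class $h$, $m_g(jh)/j$ tends to $\|h\|_g$ as $j\to\infty$. If $N$ is orientable and $k=d-1$, then $m_g(h)=\|h\|_g$.
\end{theorem}

Ma\~n\'e \cite{Mane} asked whether the minimizers of a generic Lagrangian system are periodic. Carried over to currents, his conjectures say that, for a residual set of metrics in each conformal class,
\begin{itemize}
\item (M1): every class with a rational direction has a periodic minimizer
\item (M2): for $c$ in an open dense set, the $(g,c)$-minimizers are periodic
\item (M3): for $c$ in an open dense set, the classes of the $(g,c)$-minimizers have a rational direction.
\end{itemize}
In codimension one, (M1) is contained in Theorem \ref{federer}. Bessi and Massart \cite{BM} proved all three statements, together with uniqueness, for Moser's variational problems on tori, and they remarked that codimension one seems especially well suited to the conjectures. We show that the restriction on the codimension cannot be removed.

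The minimizers we find are of the following kind.

\begin{definition}
Let $M\subset N$ be a closed connected submanifold of dimension $k+2$, with a smooth oriented $k$-dimensional foliation whose leaves are all dense in $M$. Let $\xi$ be a smooth field of positive $k$-vectors tangent to the leaves, and let $\mu$ be a smooth positive density on $M$. If the current $\omega\mapsto\int_M\omega(\xi)\,d\mu$ is a cycle, we say that its image under any $C^2$ diffeomorphism of $N$ is diffuse.
\end{definition}

A diffuse cycle gives no mass to any set of finite $k$-dimensional Hausdorff measure. Hence a non-zero linear combination of diffuse cycles with disjoint supports is never periodic.

\begin{theorem}\label{main}
Let
\begin{itemize}
\item $k\ge4$
\item $\Sigma_1,\dots,\Sigma_b$ be disjoint, closed, connected, oriented $k$-dimensional submanifolds of $N$ whose real homology classes are linearly independent
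\item the normal bundle of each $\Sigma_i$ have three everywhere independent sections.
\end{itemize}
Then there is a non-empty set $\mathcal G$ of smooth metrics on $N$, open in the $C^{2k+12}$ topology, with the following property. For each $g\in\mathcal G$ there are diffuse cycles $T_1^g,\dots,T_b^g$, with disjoint supports and $[T_i^g]=[\Sigma_i]$, such that
\begin{itemize}
\item every linear combination of the $T_i^g$ is the only minimizer in its class
\item for every $c$ in a non-empty open cone $\mathcal C_i\subset H^k(N;\R)$, which does not depend on $g$, the $(g,c)$-minimizers are the positive multiples of $T_i^g$.
\end{itemize}
\end{theorem}

Thus (M1) and (M2) fail on an open set of metrics, and in particular on an open set of conformal factors. This happens, for instance, for the class of $\T^4$ in $\T^7$. When the codimension is large, periodic minimizers disappear from all classes at once.

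\begin{corollary}\label{all}
Let $k\ge4$ and $d\ge2k+3$. On every closed connected $d$-manifold there is a non-empty $C^{2k+12}$-open set of metrics $g$ such that
\begin{itemize}
\item every $h\in H_k(N;\R)$ has a unique minimizer $T_h$, and $T_h$ is not periodic unless $h=0$
\item $m_g(h)>\|h\|_g$ for every integral class $h$ which is not a torsion class
\item if $Z_j$ is an integral cycle of least mass in $jh$, then $Z_j/j$ converges weakly to $T_h$.
\end{itemize}
\end{corollary}

The conjectures fail already in codimension two, and (M3) fails too.

\begin{theorem}\label{two}
In each of the following cases there are a closed manifold $N$ of dimension $k+2$, a class $h\in H_k(N;\R)$, a non-empty open cone $\mathcal C\subset H^k(N;\R)$ and a non-empty $C^\infty$-open set $\mathcal G$ of metrics with this property: for $g\in\mathcal G$ the $(g,h)$-minimizer is unique and diffuse, and its positive multiples are the only $(g,c)$-minimizers for every $c\in\mathcal C$.
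\begin{itemize}
\item[(a)] $k\ge4$, and $h$ is an integral class.
\item[(b)] $k\ge3$, the direction of $h$ is not rational, and $\mathcal G$ contains a flat metric.
\end{itemize}
\end{theorem}

Let us compare these statements with earlier work. For $k=1$, Contreras \cite{Contreras} proved Ma\~n\'e's conjecture on surfaces in the $C^2$ topology. An example of Almgren (\cite{Federer}, 5.11; see also \cite{SL}) shows that (M1) can fail for special metrics. Liu \cite{Liu} found, in codimension at least two, open sets of metrics for which a given class satisfies $m_g(h)>\|h\|_g$. This inequality leaves open the possibility that some multiple of $h$ has an integral minimizer, which is what (M1) asks for. We know of no earlier open set of metrics on which all the multiples are excluded.

The closest work is on the stability of minimal foliations. Moser \cite{Moser88} proved that Diophantine foliations of a torus by hyperplanes persist. Nguyen \cite{Nguyen} has recently extended this to any codimension, and has shown that the perturbed foliation is calibrated. This does not contradict the conjectures: on a torus a Diophantine plane has an irrational class, and the calibrated plane moves with $c$. We use instead foliations which have no parameter that could move, either because their holonomy is a rigid action of an arithmetic group on the sphere, or because the topology of $N$ imposes a five-fold symmetry on their slope.

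Several of our ideas come from elsewhere. Herman \cite{Herman} was able to defeat a closing lemma by means of a persistent invariant set whose frequency cannot change. The rigidity of isometric actions of higher rank lattices is the theme of \cite{FM}. The correction of the volume form of the leaves to a closed form follows \cite{Rummler}, \cite{Haefliger}, \cite{HL} and, in its quantitative form, \cite{Nguyen}. The preprint \cite{Nguyen} is used as an ingredient only in Theorem \ref{two}(b). Our methods give nothing for $k\le2$, nor in the $C^2$ topology.

\section{A minimal foliation close to a model is calibrated}\label{calib}

Let $Gr$ be the bundle of oriented $k$-planes tangent to $N$. We represent a plane by a simple $k$-vector $\xi$. For a metric $g$ and a $k$-form $\omega$ we define a function on $Gr$ by
$$D_{g,\omega}(\xi)=1-\frac{\omega(\xi)}{|\xi|_g}.$$
A model consists of a smooth metric $g_0$, a submanifold $M$ and a $k$-form $\Omega$ which satisfy three hypotheses.

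\begin{itemize}
\item (H1): $M$ is a closed submanifold of dimension $k+2$, with components $M_1,\dots,M_b$; the case $M=N$ is allowed. It carries an oriented $k$-dimensional foliation $\F$ and a transverse $2$-dimensional foliation, and these make $(M,g_0)$ locally a Riemannian product.
\end{itemize}
We call the directions of $\F$ horizontal and the transverse ones vertical. Forms on $M$ split into types $(i,j)$, where $i$ is the horizontal degree. We have $d=d_h+d_v$ and $d_hd_v=-d_vd_h$. Let $\xi_0$ be the positive $g_0$-unit $k$-vector of $\F$, and set
$$T_i(\omega)=\frac1{\vol(M_i)}\int_{M_i}\omega(\xi_0)\,d\vol,$$
where the volume is that of $g_0$. Stokes' theorem in product charts shows that $T_i$ is a cycle.

For a metric $g$ and $z\in M$, let $\chi_g(z)$ be the $k$-form on $T_zN$ obtained by composing the $g$-orthogonal projection on $T_z\F$ with the $g$-volume form of $T_z\F$. Then $\mass_g(T_i)=T_i(\chi_g)$. Let $Z\subset Gr$ be the submanifold of the planes $T_z\F$, $z\in M$.

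\begin{itemize}
\item (H2): $\Omega$ is smooth and closed on $N$, and equals $\chi_{g_0}$ along $M$. The function $D_{g_0,\Omega}$ is positive outside $Z$, and along $Z$ its Hessian is positive definite in the directions normal to $Z$.
\item (H3): There are linear operators $S_0$ and $S_1$, bounded from $H^{s+1}(M)$ to $H^s(M)$ for every integer $s\ge0$, with the following properties. If $\varphi$ has type $(k,0)$ and $T_i(\varphi)=0$ for all $i$, then $S_0\varphi$ has type $(k-1,0)$ and $d_hS_0\varphi=\varphi$. If $\gamma$ has type $(k-1,1)$ and $d_h\gamma=0$, then $S_1\gamma$ has type $(k-2,1)$ and $d_hS_1\gamma=\gamma$.
\end{itemize}

Throughout the paper we set $r_0=k+7$.

\begin{proposition}\label{calibration}
Given a model, there is $\epsilon>0$ for which the following holds. Let
\begin{itemize}
\item $g$ be a $C^{r_0}$ metric with $\|g-g_0\|_{C^{r_0}}<\epsilon$, for which the leaves of $\F$ are minimal submanifolds of $N$
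\item $\Omega'$ be a smooth closed $k$-form with $\|\Omega'-\Omega\|_{C^{r_0}}<\epsilon$, and such that $T_i(\Omega')=\mass_g(T_i)$ for all $i$.
\end{itemize}
Then $T(\Omega')\le\mass_g(T)$ for every $k$-cycle $T$. Equality holds if and only if $T=\sum t_iT_i$ with all $t_i\ge0$.
\end{proposition}

\begin{proof}
We look for an exact correction of $\Omega'$ which calibrates the leaves. Along $M$ we set $\sigma=\chi_g-\Omega'$. This is $O(\epsilon)$ in $C^{r_0}$, and $T_i(\sigma)=0$ for all $i$. We denote by $\sigma^{i,j}$ the components of the pull-back of $\sigma$ to $M$.

\smallskip
\noindent{\bf First step: the directions tangent to $M$.} Let $e_1,\dots,e_k$ be a positive $g$-orthonormal basis of $T_z\F$, and let $H$ be the mean curvature vector of the leaf. Rummler's formula \cite{Rummler}, which is the first variation of volume, says that on $M$
$$d\chi_g(v,e_1,\dots,e_k)=-g(H,v)\qquad\forall v\in T_zM.$$
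Here $H=0$ and $\Omega'$ is closed, so the $(k,1)$ component of $d\sigma$ vanishes:
$$d_v\sigma^{k,0}+d_h\sigma^{k-1,1}=0.$$
Set $\theta_0=S_0\sigma^{k,0}$ and $\gamma=\sigma^{k-1,1}-d_v\theta_0$. Then
$$d_h\gamma=d_h\sigma^{k-1,1}+d_vd_h\theta_0=d_h\sigma^{k-1,1}+d_v\sigma^{k,0}=0.$$
We can therefore define $\theta=\theta_0+S_1\gamma$. The components of $d\theta$ of types $(k,0)$ and $(k-1,1)$ are $\sigma^{k,0}$ and $\sigma^{k-1,1}$. Moreover $\theta$ is $O(\epsilon)$ in $H^{r_0-3}(M)$, hence in $C^3$, because $r_0-3>3+(k+2)/2$.

\smallskip
\noindent{\bf Second step: the directions normal to $M$.} We write the points of a tubular neighborhood of $M$ as $(z,y)$, with $z\in M$ and $y$ normal to $M$ at $z$, and we set $q(z,y)=z$. For such a $y$, let $\beta_z(y)$ be the form of type $(k-1,0)$ whose value on horizontal vectors $e_2,\dots,e_k$ is $\sigma(y,e_2,\dots,e_k)$. Define $\theta'$ at the point $(z,y)$ as $q^*(\beta_z(y))$.

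The form $\theta'$ is linear in $y$, so it vanishes along $M$. Hence $d\theta'$ pulls back to zero on $M$, and
$$d\theta'(v,e_2,\dots,e_k)=\sigma(v,e_2,\dots,e_k)$$
when $v$ is normal to $M$. On the other hand, $q^*d\theta$ vanishes as soon as one of its arguments is normal. Take a fixed cut-off function $\zeta$, equal to $1$ near $M$, and set
$$\omega=\Omega'+d\big(\zeta\,(q^*\theta+\theta')\big).$$
If $M=N$ this simply means $\omega=\Omega'+d\theta$. The form $\omega$ is closed, $\omega-\Omega$ is $O(\epsilon)$ in $C^2$, and along $M$
\begin{equation}\label{jet}
\omega(v,e_2,\dots,e_k)=\chi_g(v,e_2,\dots,e_k)\qquad
\forall v\in T_zN,\ \forall e_2,\dots,e_k\in T_z\F.
\end{equation}

\smallskip
\noindent{\bf Third step: $\omega$ is a calibration.} Let $D=D_{g,\omega}$. On the fiber $Gr_z$, $z\in M$, the function $D_{g,\chi_g}$ attains its minimum $0$ at $T_z\F$. By (\ref{jet}), $D$ agrees with it to first order at that point. Thus $D$ vanishes on $Z$, and so does its derivative along the fibers of $Gr$. It follows that, along $Z$, $dD$ is the pull-back of a continuous field of covectors $\Lambda_z\in T_z^*N$.

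Let $S$ be a small compact piece of a leaf, and let $\phi_t$ be the flow of a vector field $Y$ on $N$ which vanishes near $\partial S$. Evaluating $D$ on tangent planes, we have
$$\int_{\phi_tS}D\,d\vol_g=\vol_g(\phi_tS)-\int_{\phi_tS}\omega.$$
At $t=0$ the derivative of the right-hand side is zero, because $S$ is minimal and $\omega$ is closed. That of the left-hand side is $\int_S\Lambda(Y)\,d\vol_g$, because $D=0$ on $Z$. Since $S$ and $Y$ are arbitrary, $\Lambda=0$.

So $D$ vanishes to first order on $Z$, and it is $O(\epsilon)$-close in $C^2$ to $D_{g_0,\Omega}$. We now use (H2). If $\epsilon$ is small, Taylor's formula in the normal directions gives $D>0$ outside $Z$ in a fixed neighborhood of $Z$. Outside this neighborhood, $D>0$ by compactness. Hence $\omega$ has comass $1$, and the planes of $Z$ are the only ones it calibrates.

\smallskip
\noindent{\bf End of the proof.} For every cycle $T$ we get $T(\Omega')=T(\omega)\le\mass_g(T)$. Equality holds for the non-negative combinations of the $T_i$.

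Conversely, suppose that equality holds. The polar $k$-vector of $T$ is a convex combination of simple unit $k$-vectors, and almost everywhere these must be calibrated by $\omega$. Thus $T=\xi_0\,\mu$ for a positive measure $\mu$ on $M$. Let $f$ be a smooth function on $M$ with zero mean on each $M_i$. By (H3), $f=d\eta(\xi_0)$ for some smooth $(k-1)$-form $\eta$ on $M$, which we extend to $N$. Then $\int f\,d\mu=T(d\eta)=0$. Therefore $\mu$ is proportional to the volume on each $M_i$.
\end{proof}

\begin{corollary}\label{cone}
Given a model with $b=1$, there is an open cone $\mathcal C$ containing $[\Omega]$ with the following property. Let $g$ be close enough to $g_0$ in $C^{r_0}$, and let the leaves of $\F$ be minimal for $g$. Then $T_1$ is the only minimizer in its class, and for every $c\in\mathcal C$ the $(g,c)$-minimizers are the positive multiples of $T_1$.
\end{corollary}

\begin{proof}
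Fix a linear space $\mathcal K$ of smooth closed forms which maps isomorphically onto the annihilator of $[T_1]$ in $H^k(N;\R)$. Since $T_1(\Omega)=1$, the classes $t[\Omega+\kappa]$, with $t>0$ and $\kappa$ in a small open ball about $0$ in $\mathcal K$, form an open cone $\mathcal C$. The number $a=\mass_g(T_1)$ is close to $1$. It suffices to apply Proposition \ref{calibration} to $\Omega'=a(\Omega+\kappa)$.
\end{proof}

\section{Suspensions with rigid holonomy}\label{rigid}

Let $B$ be a closed, connected, oriented $k$-manifold, with a Riemannian metric of volume $1$, and let $\rho\colon\pi_1(B)\to SO(3)$ be a homomorphism. We denote by $V_l$ the irreducible unitary representation of $SO(3)$ of dimension $2l+1$, and by $V$ the Hilbert sum of the $V_l$ for $l\ge1$. Through $\rho$, these spaces are $\pi_1(B)$-modules and define flat Hermitian bundles over $B$.

\begin{definition}
We say that $\rho$ is rigid if $H_0(\pi_1(B);V)=H_1(\pi_1(B);V)=0$.
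\end{definition}

This is ordinary group homology, in which no closure is taken. In a flat orthonormal frame of $V_l$, the Hodge Laplacian $\Delta=d\delta+\delta d$ acts on each component separately. Hence the elliptic estimates
\begin{equation}\label{elliptic}
\|\eta\|_{H^{a+2}(B)}\le C_a\big(\|\Delta\eta\|_{H^a(B)}+\|\eta\|_{L^2(B)}\big)
\end{equation}
hold for $V_l$-valued forms with constants independent of $l$.

\begin{lemma}\label{gap}
The homomorphism $\rho$ is rigid if and only if there is $\lambda>0$ such that, for all $l\ge1$, the eigenvalues of $\Delta$ on $V_l$-valued forms of degrees $0$ and $1$ are at least $\lambda$.
\end{lemma}

\begin{proof}
By means of the Hodge star, we may replace the degrees $0,1$ by $k,k-1$. Smooth $V$-valued forms are a fine resolution of the local system $V$. By Poincar\'e duality, their cohomology in degree $k-i$ is $H_i(B;V)$, which equals $H_i(\pi_1(B);V)$ for $i\le1$. So $\rho$ is rigid if and only if all smooth closed $V$-valued forms of degrees $k$ and $k-1$ are exact.

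Suppose that the eigenvalues are bounded below. By (\ref{elliptic}), $\Delta^{-1}$ acts on smooth $V$-valued forms of these two degrees, and it commutes with $d$. A closed form $\eta$ is then equal to $d(\delta\Delta^{-1}\eta)$.

Conversely, suppose that $\rho$ is rigid. By the open mapping theorem for Fr\'echet spaces, there are $a$ and $C$ such that every smooth closed $\eta$ of degree $k$ or $k-1$ has a primitive $\theta$ with $\|\theta\|_{L^2}\le C\|\eta\|_{H^a}$. Let $\eta$ be a closed eigenform of $L^2$ norm $1$, with eigenvalue $t\le1$. By (\ref{elliptic}), $\|\eta\|_{H^a}$ is bounded by a constant. Thus
$$1=\langle d\theta,\eta\rangle=\langle\theta,\delta\eta\rangle\le C'\sqrt t,$$
which bounds $t$ from below. All forms of degree $k$ are closed. If $\eta$ is an eigenform of degree $k-1$ which is not closed, then $d\eta$ is an eigenform of degree $k$ with the same eigenvalue. This proves the bound in all cases.
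\end{proof}

In Appendix \ref{arith} we give a closed oriented $4$-manifold $B_0$, with fundamental group $\Gamma$, and a rigid homomorphism $\rho_0\colon\Gamma\to SO(3)$ which lifts to $SU(2)$.

\begin{lemma}\label{product}
If $\pi_1(B)=\Pi\times\Gamma$ for some group $\Pi$, then the composition of $\rho_0$ with the projection on $\Gamma$ is rigid.
\end{lemma}

\begin{proof}
In the Hochschild-Serre spectral sequence, the terms $H_i(\Pi;H_j(\Gamma;V))$ vanish for $j\le1$.
\end{proof}

The suspension of $\rho$ is the flat bundle
$$\pi\colon M=(\tilde B\times S^2)/\pi_1(B)\longrightarrow B.$$
We give it the metric induced by the product metric, and the foliation $\F$ induced by the sets $\tilde B\times\{\hbox{point}\}$. Then (H1) holds, and the cycle $T_1$ of Section \ref{calib} satisfies $\pi_*[T_1]=[B]$.

We shall use spherical harmonics along the fibers, complexifying when necessary. The space of functions on $S^2$ contains each $V_l$, $l\ge0$, once. The space of $1$-forms, or of vector fields, contains each $V_l$, $l\ge1$, twice, and it does not contain $V_0$. Let $E$ be a Euclidean bundle over $B$ with a metric connection. A section $w$ of $\pi^*E$, or of its tensor product with the vertical tangent bundle, splits accordingly into sections $w_l$ of $E\otimes V_l$ over $B$, counted with these multiplicities. Horizontal derivatives respect the splitting. In product charts one sees that, for each integer $s\ge0$, the square of the norm of $H^s(M)$ is equivalent to
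\begin{equation}\label{norm}
\sum_l\sum_{a=0}^s(1+l)^{2(s-a)}\|w_l\|^2_{H^a(B)}.
\end{equation}

\begin{lemma}\label{H3}
If $\rho$ is rigid, its suspension satisfies (H3), and every leaf is dense.
\end{lemma}

\begin{proof}
On the components with $l\ge1$ we define both $S_0$ and $S_1$ as $\delta\Delta^{-1}$. Forms of type $(k-1,1)$ have no other components. The component $l=0$ of a form $\varphi$ of type $(k,0)$ is an ordinary $k$-form on $B$, whose integral is $T_1(\varphi)$. On it we define $S_0$ as $\delta$ composed with the Green operator of $B$. The required identities follow as in Lemma \ref{gap}. By that lemma, (\ref{elliptic}) and (\ref{norm}), the operators are bounded on every $H^s(M)$.

Suppose that the closure $G$ of the image of $\rho$ is a proper subgroup of $SO(3)$. By the Peter-Weyl theorem applied to $L^2(SO(3)/G)$, some $V_l$ with $l\ge1$ has a non-zero $G$-invariant vector. This is a parallel section, which contradicts Lemma \ref{gap}. So the image of $\rho$ is dense, and so are the leaves.
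\end{proof}

\section{Rigid suspensions persist as minimal foliations}\label{persist}

Let $\nu$ be a Euclidean vector bundle over $B$, possibly of rank zero, with a metric connection. We write the points of $\pi^*\nu$ as $(z,y)$, with $z\in M$ and $y\in\nu_{\pi(z)}$, and we set $U_t=\{|y|\le t\}$. The projection $p\colon\pi^*\nu\to B$ is a bundle whose fiber is the Riemannian product of $S^2$ and a Euclidean space. It has a connection, given by $\F$ and by the connection of $\nu$. Let $g_1$ be the metric for which the horizontal spaces are orthogonal to the fibers and project isometrically to $B$. We set
\begin{equation}\label{metric}
g_0=e^{|y|^2}g_1,\qquad\Omega=p^*\vol_B.
\end{equation}

Consider a positively oriented plane at $(z,y)$ which is the graph of a linear map $A$ from the horizontal space to the tangent space of the fiber. On this plane
\begin{equation}\label{D}
D_{g_0,\Omega}=1-e^{-k|y|^2/2}\det(I+A^*A)^{-1/2}.
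\end{equation}
On all other planes $D_{g_0,\Omega}\ge1$. Therefore the conditions of (H2) hold on $\pi^*\nu$, with $M$ as the zero section.

\begin{proposition}\label{persistence}
Let $\rho$ be rigid and let $r=2k+12$. For every metric $g$ on $U_1$ which is close enough to $g_0$ in $C^r$, there is a $C^{r_0+1}$ diffeomorphism $\Psi_g$ of $U_1$ such that
\begin{itemize}
\item the leaves of $\F$ are minimal submanifolds of $U_1$ for the metric $\Psi_g^*g$
\item $\Psi_g$ is the identity outside $U_{1/2}$
\item $\Psi_g$ tends to the identity in $C^{r_0+1}$ as $g$ tends to $g_0$ in $C^r$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $w=(w',w'')$, where $w'$ is a small vertical vector field on $M$ and $w''$ is a small section of $\pi^*\nu$. We define
$$\Phi_w(z)=\big(\exp_zw'(z),\,w''(z)\big)\in U_1,$$
where $\exp$ is the exponential map of the sphere through $z$. The image of a plaque of $\F$ under $\Phi_w$ is a local section of $p$. Its $g$-volume is the integral over the plaque of a smooth function of $z$, $w$, the horizontal derivative $\nabla_hw$, and $g\circ\Phi_w$.

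Let $\mathcal E(w,g)$ be the Euler-Lagrange expression of this integral. It is a section of the same bundle as $w$. Its value at $z$ is a fixed smooth function of $z$, $w$, $\nabla_hw$, $\nabla_h^2w$ and the $1$-jet of $g$ at $\Phi_w(z)$. No vertical derivative of $w$ occurs. The variations of $w$ produce all variation fields tangent to the fibers of $p$, and these fibers are complementary to the images of the plaques. So $\mathcal E(w,g)=0$ means that $\Phi_w$ sends every leaf to a $g$-minimal submanifold.

Set $s=2k+9$, so that $H^s(M)$ is an algebra and embeds in $C^{r_0+1}$. Let
$$X=\{w\ \colon\ w,\ \nabla_hw,\ \nabla_h^2w\in H^s(M)\},$$
with its natural Hilbert norm. The $1$-jet of $g$ is of class $C^{s+2}$, and composition $(F,\Phi)\mapsto F\circ\Phi$ is a $C^1$ map from $C^{s+2}\times H^s$ to $H^s$. Thus $\mathcal E$ is a $C^1$ map from a neighborhood of $(0,g_0)$ in $X\times C^r$ to $H^s(M)$.

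For $g=g_0$, the volume integrand is
$$1+\tfrac12|\nabla_hw|^2+\tfrac k2|w''|^2$$
up to terms of order at least three in $(w,\nabla_hw)$. Hence $\mathcal E(0,g_0)=0$, and the derivative with respect to $w$ at this point is
$$\mathcal L(w',w'')=\big(\nabla_h^*\nabla_hw',\ \nabla_h^*\nabla_hw''+kw''\big).$$

The operator $\mathcal L$ acts separately on the components $w_l$. The field $w'$ has only components with $l\ge1$, and on them $\mathcal L\ge\lambda$ by Lemma \ref{gap}. On the components of $w''$ we have $\mathcal L\ge k$. The estimates (\ref{elliptic}) hold for $\mathcal L$ too, uniformly in $l$ and for the same reason. So the inverse of $\mathcal L$ on the $l$-th component is bounded from $H^a(B)$ to $H^{a+2}(B)$, uniformly in $l$. By (\ref{norm}), $\mathcal L$ is an isomorphism from $X$ to $H^s(M)$.

The implicit function theorem in Banach spaces now gives $w=w(g)\in X$ such that $\mathcal E(w,g)=0$, and $w(g)\to0$ as $g\to g_0$. Take a cut-off function $\zeta(|y|)$, equal to $1$ near $y=0$ and supported in $U_{1/2}$, and set
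$$\Psi_g(z,y)=\big(\exp_z(\zeta w'(z)),\ y+\zeta w''(z)\big).$$
This map is $C^{r_0+1}$-close to the identity, so it is a diffeomorphism. Its restriction to $M$ is $\Phi_w$.
\end{proof}

\section{An irrational vertex on a flat manifold}\label{flat}

In this section we prove Theorem \ref{two}(b). We need the following result, which is Theorem 1.1 of \cite{Nguyen}, together with the remark made there on general lattices.

\begin{theorem}[\cite{Nguyen}]\label{nguyen}
Let $\T$ be the quotient of a Euclidean space $P\oplus P^\perp$ by a lattice, and let $g_0$ be its flat metric. Suppose that the projections $\eta_P$ on $P$ of the non-zero vectors $\eta$ of the dual lattice satisfy $|\eta_P|\ge C|\eta|^{-n}$ for some $C,n>0$. Then there is a continuous map $g\mapsto u(g)$, from a $C^\infty$ neighborhood of $g_0$ to the smooth maps $\T\to P^\perp$ of zero mean, such that
\begin{itemize}
\item $u(g_0)=0$, and ${\rm id}+u(g)$ is a diffeomorphism which sends the translates of $P$ to $g$-minimal submanifolds
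\item no other smooth map of zero mean has this property in a ball of fixed radius about $u(g)$, for a fixed Sobolev norm.
\end{itemize}
\end{theorem}

Let $k\ge3$ and $\varpi=e^{2\pi i/5}$. We embed the ring $\Z[\varpi]$ as a lattice in $\C^2$ by $\varpi\mapsto(\varpi,\varpi^2)$, and we set
$$\T=(\C^2\times\R^{k-2})/(\Z[\varpi]\times\Z^{k-2}),\qquad
P=\C\times\{0\}\times\R^{k-2}.$$
The isometry
$$\tau(z_1,z_2,t)=\big(\varpi z_1,\ \varpi^2z_2,\ t+(1/5,0,\dots,0)\big)$$
generates a free action of $\Z/5\Z$ on $\T$, which preserves $P$ and its orientation. Let $N=M=\T/\tau$. Let $\F$ be the foliation parallel to $P$, and let $\Omega$ be the volume form of $P$. Hypotheses (H1) and (H2) are clear, the second as in (\ref{D}).

\smallskip
\noindent{\bf Observation 1.} The plane $P$ is Diophantine. Indeed, the Euclidean product of $a,a'\in\Z[\varpi]$ is half the trace of $a\bar a'$, so it is rational. Hence the dual lattice of $\Z[\varpi]$ is contained in $\frac1j\Z[\varpi]$ for some integer $j$. If $(a_1,a_2)$ is a non-zero element of $\Z[\varpi]$, then $|a_1|^2|a_2|^2$ is its algebraic norm, which is at least $1$. It follows that $|\eta_P|\ge C|\eta|^{-1}$ for all non-zero dual vectors $\eta$. In particular the leaves are dense.

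\smallskip
\noindent{\bf Observation 2.} Hypothesis (H3) holds. Forms on $N$ are $\tau$-invariant forms on $\T$. Let $\delta_h$ be the adjoint of $d_h$, and let $\Delta_h=d_h\delta_h+\delta_hd_h$. We define $S_0$ and $S_1$ as $\delta_h\Delta_h^{-1}$ on the non-zero Fourier modes, and as zero on the constant mode. These operators commute with $\tau$, and by Observation 1 they lose at most one derivative.

It remains to check that the forms in (H3) have no constant mode. For type $(k,0)$, this is the condition $T_1(\varphi)=0$. For type $(k-1,1)$, the constant mode is a $\tau$-invariant element of $\Lambda^{k-1}P^*\otimes(P^\perp)^*$. The eigenvalues of $\tau$ on the first factor are $1$ and $\varpi^{\pm1}$, and on the second they are $\varpi^{\pm2}$. No product of these equals $1$, so the constant mode vanishes.

\smallskip
\noindent{\bf Observation 3.} The direction of $h=[T_1]$ is not rational. Indeed, the lift of $T_1$ to $\T$ is Poincar\'e dual to a multiple of the area form of the variable $z_2$. The periods of this form on the pairs $(1,\varpi)$ and $(1,\varpi^2)$ are $\sin(4\pi/5)$ and $-\sin(2\pi/5)$. Their ratio is irrational, since $\sin(2\pi/5)/\sin(4\pi/5)=(1+\sqrt5)/2$.

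\smallskip
\noindent{\bf End of the proof.} Let $g$ be a metric on $N$ close to $g_0$ in $C^\infty$. We lift it to $\T$ and set $\Psi={\rm id}+u(g)$. The conjugate $\tau\Psi\tau^{-1}$ is also of the form ${\rm id}+\tilde u$, where $\tilde u$ is small, has values in $P^\perp$ and has zero mean. It also sends the translates of $P$ to $g$-minimal submanifolds. By the uniqueness in Theorem \ref{nguyen}, $\Psi$ commutes with $\tau$.

So $\Psi$ descends to a diffeomorphism of $N$. It is close to the identity, and therefore acts trivially on homology. Corollary \ref{cone} applies to $\Psi^*g$, and the required minimizer is $\Psi_*T_1$. \qed

\section{Proof of the main theorem}

\noindent{\bf Proof of Theorem \ref{main}.} We first place a rigid suspension near each $\Sigma_i$. The three normal sections give disjoint embeddings of the manifolds $\Sigma_i\times\R^3$ in $N$. Let $W_i$ and $B_i$ be the submanifolds of $\Sigma_i\times\R^3$ given by Lemma \ref{surgery}, for the group $\Gamma$ of Appendix \ref{arith}. We orient $B_i$ so that it is homologous to $\Sigma_i$. By Lemma \ref{product}, $\rho_0$ induces a rigid homomorphism on $\pi_1(B_i)=\pi_1(\Sigma_i)\times\Gamma$. Let $\pi_i\colon M_i\to B_i$ be its suspension.

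This sphere bundle is trivial. Indeed, it is associated with a flat $SU(2)$-bundle which is defined over all of $W_i$ and is trivial over $\Sigma_i$. Up to homotopy, $W_i$ is obtained from $\Sigma_i$ by attaching cells of dimension at most $2$. Since $SU(2)$ is simply connected, the trivialization extends to $W_i$.

The normal bundle of $B_i$ in $\Sigma_i\times\R^3$ is trivial too. We may therefore embed $M_i$ as the boundary of a tubular neighborhood of $B_i$ in $\Sigma_i\times\R^3$. This embedding is homotopic to $\pi_i$. The normal bundle of $M_i$ in $N$ is the sum of a trivial line and of the normal bundle of $\Sigma_i\times\R^3$, so it has the form $\pi_i^*\nu_i$. The cycle $T_i$ of $M_i$ has the class $[B_i]=[\Sigma_i]$.

\smallskip
\noindent{\bf The metric.} We identify disjoint tubular neighborhoods of the $M_i$ with the sets $U_3^i\subset\pi_i^*\nu_i$ of Section \ref{persist}, with projections $p_i$ to $B_i$. Choose classes $c_i\in H^k(N;\R)$ with $\langle c_i,[\Sigma_j]\rangle=\delta_{ij}$. The inclusion of $U_3^j$ in $N$ factors through $B_j$ up to homotopy, so the restriction of $c_i$ to $U_3^j$ is the class of $\delta_{ij}\,p_j^*\vol_{B_j}$. Hence $c_i$ has a smooth representative $\Omega_i$ which equals $\delta_{ij}\,p_j^*\vol_{B_j}$ on $U_2^j$ for every $j$.

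For $e\in\{-1,0,1\}^b$, $e\ne0$, let $\Omega_e=\sum e_i\Omega_i$. Take a metric on $N$ which is given by (\ref{metric}) on each $U_2^i$. Multiply it by a function $\ge1$ which equals $1$ on the $U_1^i$, and which is so large outside the $U_2^i$ that all the $\Omega_e$ have comass less than $1$ there. Call the result $g_0$.

Consider the union of those $M_i$ for which $e_i\ne0$, and reverse the orientation of the leaves where $e_i=-1$. By (\ref{D}) and Lemma \ref{H3}, this union, with $g_0$ and $\Omega_e$, is a model.

Let $\mathcal G$ be a small open $C^{2k+12}$ neighborhood of $g_0$, and let $g\in\mathcal G$. We apply Proposition \ref{persistence} in each $U_1^i$. This gives a diffeomorphism $\Psi$ of $N$, close to the identity in $C^{r_0+1}$, such that the leaves of all the $M_i$ are minimal for $g'=\Psi^*g$. The metric $g'$ is close to $g_0$ in $C^{r_0}$. Set $T_i^g=\Psi_*T_i$. These cycles are diffuse by Lemma \ref{H3}, and they have disjoint supports. As $\Psi$ is homotopic to the identity, it suffices to prove the two statements for $g'$ and the $T_i$.

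\smallskip
\noindent{\bf First statement.} Let $t\in\R^b$, and choose signs $e_i=\pm1$ with $e_it_i=|t_i|$. The numbers $a_i=\mass_{g'}(T_i)$ are close to $1$. We apply Proposition \ref{calibration} to the model of $\Omega_e$ and to $\Omega'=\sum e_ia_i\Omega_i$. For every cycle $T$ homologous to $\sum t_iT_i$, it gives
$$\mass_{g'}(T)\ge T(\Omega')=\sum a_i|t_i|=\mass_{g'}\Big(\sum t_iT_i\Big).$$
Equality forces $T$ to be a linear combination of the $T_i$. Since their classes are independent, it forces $T=\sum t_iT_i$.

\smallskip
\noindent{\bf Second statement.} This is Corollary \ref{cone} for the model $(g_0,M_i,\Omega_i)$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{all}.} By Thom's theorem \cite{Thom}, every integral class has a non-zero multiple which is the image of the fundamental class of a closed oriented manifold. Since $N$ is connected, we may take this manifold connected, by forming connected sums. We represent a basis of $H_k(N;\R)$ in this way.

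As $d\ge2k+1$, general position turns these maps into embeddings with disjoint images. Their normal bundles have rank at least $k+3$, so they have three independent sections. Theorem \ref{main} now gives the first point.

The minimum $m_g(h)$ is attained, by the compactness theorem for integral currents, so the second point follows from the first. By Theorem \ref{federer}, the masses of the cycles $Z_j/j$ tend to $\|h\|_g$. Every weak limit point of this sequence is therefore a $(g,h)$-minimizer, and so equals $T_h$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{two}(a).} Take $B=B_0\times\T^{k-4}$, with the rigid homomorphism of Lemma \ref{product}. Let $N=M$ be its suspension, and take $\nu=0$. Formula (\ref{metric}) defines a model, and we conclude by Proposition \ref{persistence} and Corollary \ref{cone}, once we know that $[T_1]$ is a rational class.

The Euler class $\varepsilon$ of the vertical tangent bundle is represented by the area form of the fibers divided by $2\pi$, which has type $(0,2)$. By the Leray-Hirsch theorem,
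$$H^k(M;\Q)=\pi^*H^k(B;\Q)\oplus\big(\pi^*H^{k-2}(B;\Q)\cup\varepsilon\big).$$
The cycle $T_1$ vanishes on the second summand. It takes rational values on the first, because $\pi_*[T_1]=[B]$. So a positive multiple $h$ of $[T_1]$ is integral. \qed

\appendix

\section{Some surgery}

\begin{lemma}\label{surgery}
Let
\begin{itemize}
\item $\Sigma$ be a closed, connected, oriented manifold of dimension $k\ge4$
\item $\Gamma$ be a finitely presented group.
\end{itemize}
Then $\Sigma\times\R^3$ contains a compact oriented submanifold $W$ of dimension $k+1$, obtained from a collar of $\Sigma$ by attaching handles of index $1$ and $2$, such that
\begin{itemize}
\item $\partial W$ is the disjoint union of $\Sigma\times\{0\}$ and of a connected manifold $B$, whose normal bundle in $\Sigma\times\R^3$ is trivial
\item $\pi_1(B)=\pi_1(W)=\pi_1(\Sigma)\times\Gamma$, where the inclusion of $\Sigma$ gives the first factor.
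\end{itemize}
\end{lemma}

\begin{proof}
We start from $W=\Sigma\times[0,1]\times\{(0,0)\}$ and attach handles to its upper boundary $B$, keeping a trivialization of the rank $2$ normal bundle of $W$. This trivialization orients $W$. Together with the outward direction, it trivializes the normal bundle of $B$. Seen from $B$, the handles have index $k$ or $k-1\ge3$. So at every stage $B$ is connected and $\pi_1(B)=\pi_1(W)$.

Let $j=1$ or $2$, and let $\mathcal D$ be an embedded $j$-disk which meets $W$ only along $\partial\mathcal D\subset B$, and leaves $W$ there in the outward direction. The normal bundle of $\mathcal D$ is trivial, of rank $k+3-j$. Along $\partial\mathcal D$ it contains the $2$-frame normal to $W$. This frame extends over $\mathcal D$, because the Stiefel manifold of $2$-frames in $\R^{k+3-j}$ is simply connected. Thickening $\mathcal D$ in the directions orthogonal to the frame, we attach a $j$-handle to $W$ and extend the trivialization.

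We first attach a $1$-handle for each generator of $\Gamma$, inside a small ball, so that the new generators of $\pi_1(W)$ are trivial in $\pi_1(\Sigma\times\R^3)$. We must then kill the relators of $\Gamma$, and the commutators of the new generators with a finite set of generators of $\pi_1(\Sigma)$. We treat them one at a time.

Each of these elements is represented by an embedded loop in $B$, which is contractible in $\Sigma\times\R^3$. A tubular neighborhood of $W$ is a regular neighborhood of a $k$-dimensional polyhedron, and this polyhedron has codimension $3$. So the complement of $W$ has the same fundamental group as $\Sigma\times\R^3$. The loop, pushed off $W$ in the outward direction, therefore bounds a disk in this complement. The disk can be embedded since $k+3\ge5$, and we attach a $2$-handle along it.
\end{proof}

\section{Some arithmetic}\label{arith}

Let $K$ be a totally real cubic field. Take the quaternion algebra over $K$ which is ramified at exactly one real place and one finite place, and let $G$ be the algebraic group of its elements of norm one. Then
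$$G_\infty=SL_2(\R)\times SL_2(\R)\times SU(2).$$
Let $\Gamma\subset G(K)$ be a torsion-free congruence subgroup. It is a cocompact lattice in $G_\infty$, because the algebra is a division algebra. It acts freely, through the first two factors, on the product $\mathbb H\times\mathbb H$ of two hyperbolic planes. Thus $B_0=\Gamma\backslash(\mathbb H\times\mathbb H)$ is a closed oriented $4$-manifold with fundamental group $\Gamma$. The third factor gives $\rho_0\colon\Gamma\to SU(2)\to SO(3)$.

We use property $(\tau)$ in the following form. For our group it follows from the Jacquet-Langlands correspondence and \cite{GJ}.

\begin{theorem}[\cite{Clozel}]\label{tau}
Let $G$ be a simply connected, absolutely almost simple group over a number field $K$, with ring of adeles $\mathbb A$. Let $v$ be a place such that $G(K_v)$ is not compact. Then $G(K_v)$ has no almost invariant vectors in the space of functions of zero mean in $L^2(G(K)\backslash G(\mathbb A))$.
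\end{theorem}

By strong approximation, $\Gamma\backslash G_\infty$ is the quotient of $G(K)\backslash G(\mathbb A)$ by a compact open subgroup of the finite adelic points. Let $X_0,X_1,X_2$ be the standard basis of the Lie algebra of either factor $SL_2(\R)$, where $X_0$ generates $SO(2)$. Since $\|\exp(tX)\phi-\phi\|\le|t|\,\|X\phi\|$, Theorem \ref{tau} gives $\lambda>0$ such that, in $L^2$ norms,
\begin{equation}\label{poincare}
\|X_0\phi\|^2+\|X_1\phi\|^2+\|X_2\phi\|^2\ge\lambda\|\phi\|^2
\end{equation}
for every smooth function $\phi$ of zero mean on $\Gamma\backslash G_\infty$.

The next proof is a uniform version of the vanishing argument of Matsushima and Shimura \cite{MS}.

\begin{lemma}
The homomorphism $\rho_0$ is rigid.
\end{lemma}

\begin{proof}
We check the criterion of Lemma \ref{gap}. Since $B_0$ is locally a product, $V_l$-valued forms have a bidegree and $d=d_1+d_2$. Moreover $\Delta=\Delta_1+\Delta_2$, where the operators $\Delta_i=d_i\delta_i+\delta_id_i$ are non-negative and preserve the bidegree. A form of degree at most $1$ is a sum of forms of bidegrees $(a,0)$ and $(0,a)$. By symmetry, it suffices to consider a form $\eta$ of bidegree $(a,0)$. For such a form
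$$\langle\Delta\eta,\eta\rangle\ge\langle\Delta_2\eta,\eta\rangle=\|d_2\eta\|^2.$$

We view $\eta$ as an equivariant form on $\mathbb H\times\mathbb H$. Let $o$ be the point fixed by $SO(2)\times SO(2)$. For $(x_1,x_2,x_3)\in G_\infty$ we set
$$\phi(x_1,x_2,x_3)=x_3^{-1}\cdot\big((x_1,x_2)^*\eta\big)_o\ \in\ \Lambda^aT_o^*\otimes V_l.$$
This function is left invariant under $\Gamma$. It has zero mean, because it transforms under $SU(2)$ by the representation $V_l$, and $l\ge1$. It is right invariant under the second $SO(2)$, because $\eta$ has degree $0$ in the second variable.

Thus, for the second factor, $X_0\phi=0$. With $X_1,X_2$ orthonormal at $o$, we have $|d_2\eta|^2=|X_1\phi|^2+|X_2\phi|^2$ and $|\eta|=|\phi|$. Applying (\ref{poincare}) to the components of $\phi$, we obtain $\|d_2\eta\|^2\ge\lambda\|\eta\|^2$, with $\lambda$ independent of $l$.
\end{proof}

\end{document}
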